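\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\size}[1]{[\![#1]\!]}
\newcommand{\one}{\mathbf 1}
\newcommand{\vh}{\widehat v}
\renewcommand{\d}{\mathop{}\!\mathrm d}
\renewcommand{\i}{\mathrm i}
\newcommand{\e}{\mathrm e}

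\title{The nonlinear quantum Boltzmann equation for the\\ excitations of a slowly driven mean-field Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We derive the nonlinear quantum Boltzmann equation for the Bogoliubov excitations of a Bose--Einstein condensate from the $N$-body Schr\"odinger equation, on arbitrarily long kinetic time intervals.
The bosons move in a three-dimensional box and interact through a fixed, generic pair potential in the mean-field scaling. Initially, the excitations have positive density and an isotropic distribution, which may be far from equilibrium.
The coupling constant drifts slowly and deterministically.
We show that, at times of order $N$, the distribution of the excitations converges to the solution of the kinetic equation when first $N$ and then the volume tend to infinity. The convergence holds in measure with respect to the size of the drift. If the drift is finally sent to zero, the limit is the usual autonomous equation.
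\end{abstract}

\section{Introduction}
We study $N$ bosons in the box $\Lambda=\prod_{i=1}^3[0,\pi L\ell_i]$ with Neumann boundary conditions, where $L\in\N$ and $\ell_1\ell_2\ell_3=1$. With $\rho:=N/|\Lambda|$, their Hamiltonian is
\begin{equation}\label{H}
H_N(g):=\sum_{j=1}^N-\Delta_j+\frac g\rho\sum_{i<j}v_\Lambda(x_i,x_j),\qquad g\in[1,2].
\end{equation}
Here $v_\Lambda(x,y)$ is the sum of $v(x-y')$ over the mirror images $y'$ of $y$, including $y$ itself. For fixed $L$, this is the mean-field scaling, and the condensate is the constant function.

In Bogoliubov's approximation, the excitations of the condensate are free quasi-particles with energy
$$\Omega(p):=\sqrt{|p|^4+2g|p|^2\vh(p)},\qquad \vh(p):=\int v(x)\e^{-\i p\cdot x}\d x .$$
Bo{\ss}mann, Pavlovi\'c, Pickl and Soffer \cite{BPPS} showed that, at fixed times, the cubic and quartic terms omitted from this approximation can be restored to any order in $N^{-1/2}$ by a finite Duhamel expansion.
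The main physical role of these terms appears only much later. They make the quasi-particles collide, and on the \emph{kinetic time scale} $t=\rho\tau$ the collisions should change the distribution $f(\tau,p)$ of the quasi-particles by an amount of order one. The predicted law \cite{Eck,KD} is the quantum Boltzmann equation
\begin{equation}\label{QB}
\partial_\tau f(r)=\frac1{8\pi^2}\int_{\R^3}\big[\cV^2\delta(\Delta)\cR(f)\big](r;x,r-x)\d x-\frac1{4\pi^2}\int_{\R^3}\big[\cV^2\delta(\Delta)\cR(f)\big](r+x;r,x)\d x .
\end{equation}
For a triple $(k;p,q)$ of momenta, we have put
\begin{gather*}
\Delta:=\Omega(k)-\Omega(p)-\Omega(q),\qquad \cR(f):=f(p)f(q)-f(k)\big(1+f(p)+f(q)\big),\\
\cV:=\frac g2\,\frac{\big(\vh(k)+\vh(p)+\vh(q)\big)\Pi+D}{\sqrt\Pi},
\end{gather*}
where, with $\sigma(p):=|p|^2/\Omega(p)$,
$$\Pi:=\sigma(k)\sigma(p)\sigma(q),\qquad D:=-\partial_g\Delta=(\vh\sigma)(p)+(\vh\sigma)(q)-(\vh\sigma)(k).$$
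Equation \eqref{QB} describes the splitting and merging of quasi-particles. It contains Beliaev and Landau damping, and it increases the bosonic entropy.

The purpose of this paper is to derive \eqref{QB} from \eqref{H}, with the mean-field limit taken before the limit of large volume. In this order of limits the spectrum is discrete, and for a generic constant $g$ no collision conserves the energy. We therefore let the coupling constant drift. We fix an arbitrary $T>0$ and solve
\begin{equation}\label{SE}
\i\partial_t\Gamma_N(t)=\big[H_N(g_\nu(t/\rho)),\Gamma_N(t)\big],\qquad g_\nu(\tau):=1+\nu(\e^\tau-1),
\end{equation}
for $0\le t\le\rho T$ and $0\le\nu\le\nu_T:=(\e^T-1)^{-1}$. The evolution is unitary and contains no noise.

Theorem~\ref{thm:main} states that the distribution of the quasi-particles at time $\rho\tau$ converges to the solution of \eqref{QB} with $g=g_\nu(\tau)$. If $\nu\to0$ afterwards, it converges to the solution with $g\equiv1$. Neither $T$ nor the initial distribution has to be small.

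The proof has two parts. For fixed $L$, the drift carries the triples of modes through resonance one at a time, and each passage is a Landau--Zener transition. The phases accumulated between the passages are of order $N$. After integration over $\nu$, they remove the interference between different collision histories, so the occupation numbers become a Markov chain. We then prove a law of large numbers for this chain as $L\to\infty$.

The result has the following limitations. The limits are iterated, and we obtain no rate. The convergence holds in measure in $\nu$, and not for each $\nu$. The regime in which $g$ is exactly constant and $L$ grows like a power of $\rho$ is not covered.

\bigskip
\noindent\textbf{Notation.}
We write $A\ls B$ if $A\le CB$, and $A\asymp B$ if $A\ls B\ls A$. Constants may depend on $v$, the $\ell_i$, $T$ and the initial distribution. Other dependences are specified where they occur. We set $\lr p:=(1+|p|^2)^{1/2}$, and we identify a radial function with the corresponding function of $|p|$.

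\section{Known results}
\subsection{Bogoliubov theory and its corrections}
Let $\mathcal P:=\{(m_i/(L\ell_i))_{i=1}^3:\ m\in\N_0^3\setminus\{0\}\}$ be the set of \emph{modes}. For $p\in\mathcal P\cup\{0\}$, let $\varphi_p$ be the positive multiple of $\prod_i\cos(p_ix_i)$ with $\int_\Lambda\varphi_p^2=|\Lambda|$. Then
$$v_\Lambda(x,y)=|\Lambda|^{-1}\sum_{p\in\mathcal P\cup\{0\}}\vh(p)\varphi_p(x)\varphi_p(y).$$
The number $c_{kpq}:=|\Lambda|^{-1}\int_\Lambda\varphi_k\varphi_p\varphi_q\in[0,1]$ is non-zero precisely when $k_i=|p_i\pm q_i|$ for each $i$ and some signs. In that case $c_{kpq}^2=1/8$, provided all nine components are positive.

Let $\mathcal F$ be the bosonic Fock space over $\{\varphi_0\}^\perp$, with annihilation operators $a_p$, $p\in\mathcal P$, and number operator $\cN$. The map $\mathfrak U_N$ of Lewin, Nam, Serfaty and Solovej \cite{LNSS} removes the condensed particles and is unitary from $L^2_{\rm sym}(\Lambda^N)$ onto $\one(\cN\le N)\mathcal F$. It transforms $a_0^*a_0$ into $N-\cN$ and $a_p^*a_0$ into $a_p^*\sqrt{N-\cN}$, and it leaves $a_p^*a_q$ unchanged.

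We subtract from $\mathfrak U_NH_N(g)\mathfrak U_N^*$ the constant $g\vh(0)(N-1)/2$ and extend it by $\sum|p|^2a_p^*a_p$ to $\cN>N$. Call the resulting operator $\HH(g)$. With $\lambda:=N^{-1/2}$, Taylor expansion of the square roots gives, for fixed $L$,
\begin{equation}\label{expansion}
\norm{(\HH-\HH_2-\lambda\HH_3-\lambda^2\HH_4)\psi}\ls\lambda^3\norm{(\cN+1)^3\psi}.
\end{equation}
The coefficients are independent of $N$. The first two are
$$\HH_2=\sum_p|p|^2a_p^*a_p+\frac g2\sum_p\vh(p):\!(a_p+a_p^*)^2\!:\,,\qquad
\HH_3=g\sum_{k,p,q}\vh(p)c_{kpq}:\!(a_p+a_p^*)a_k^*a_q\!:\,,$$
where the colons denote normal ordering. The operator $\HH_4$ is a symmetric polynomial of degree four. Since $\sum_p\vh(p)<\infty$, both $\HH_3$ and $\HH_4$ are bounded relative to $(\cN+1)^2$.

The quasi-particle operators $b_p=b_p(g)$ are defined by
$$a_p+a_p^*=\sigma(p)^{1/2}(b_p+b_p^*),\qquad a_p-a_p^*=\sigma(p)^{-1/2}(b_p-b_p^*).$$
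Then $\HH_2=\sum\Omega(p)b_p^*b_p$ up to a constant, which we drop from $\HH_2$ and $\HH$. A \emph{configuration} is a finitely supported $n\in\N_0^{\mathcal P}$. The normalised joint eigenvectors $\xi_n(g)$, with $b_p^*b_p\xi_n=n_p\xi_n$, form a basis of $\mathcal F$ that depends smoothly on $g$. Their energies are $E_n(g):=\sum n_p\Omega(p)$.

For distinct $k,p,q$, substitution shows that the coefficient of $b_k^*b_pb_q$ in $\HH_3$ is
\begin{equation}\label{vertex}
\frac{g\,c_{kpq}}{2\sqrt\Pi}\Big(\vh(p)\big(\Pi+\sigma(p)\big)+\vh(q)\big(\Pi+\sigma(q)\big)+\vh(k)\big(\Pi-\sigma(k)\big)\Big)=c_{kpq}\cV .
\end{equation}
For $p=q\neq k$, the coefficient is half of this.

The quadratic evolution approximates the $N$-body dynamics in norm at fixed times \cite{LNS}, and corrections of every order were constructed in \cite{BPPS,BPPS2}. For a recent norm approximation whose error grows only linearly in time, see \cite{BBM}. In all these results the effect of $\HH_3$ remains small.

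\subsection{Kinetic equations}
The rate at which a quasi-particle splits was computed by Beliaev \cite{Bel}; see \cite{DLN} for a mathematical treatment by Fermi's golden rule. Isotropic equations of the type \eqref{QB} were analysed in \cite{AGT,ST}.

The works closest to ours are those of Chen and Hott \cite{CH1,CH2}. They extract cubic Boltzmann collision terms from the many-body dynamics near a condensate, on times that grow like a power of $\log N$. On those times the collision terms are subleading corrections. For a weakly interacting Fermi gas, damping at the kinetic time was obtained in \cite{MNST}.

For classical waves, kinetic equations have been derived by Deng and Hani \cite{DH1,DH2} and, for three-wave interactions with noise, by Staffilani and Tran \cite{StT}. We know of no earlier derivation of the nonlinear equation \eqref{QB} on the kinetic time scale.

Two older ideas enter our proof. Describing a slowly driven quantum system by a sequence of Landau--Zener transitions \cite{Zen,Hag} goes back to Hill and Wheeler \cite{HW} and was developed by Wilkinson \cite{Wil}. Passing from a Markov collision process to a nonlinear kinetic equation is the programme of Kac \cite{Kac}. We prove the versions needed here.

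\section{Main results}
\subsection{Assumptions}
\begin{itemize}
\item[A1] \emph{Box and potential.} The numbers $\ell_1^{-2},\ell_2^{-2},\ell_3^{-2}$ are rationally independent. The potential $v$ is a radial Schwartz function with $\vh(r)>0$ and $-r/2\le\vh\,'(r)\le0$ for all $r\ge0$.
\item[A2] \emph{Simple resonances.} For every $L\in\N$ and $g\in[1,2]$, the group of finitely supported $m\in\Z^{\mathcal P}$ with $\sum m_p\Omega(p)=0$ has rank at most one. For $g=1$, it is trivial.
\item[A3] \emph{Initial data.} The function $f_0$ is radial and continuous, with $0\le f_0(p)\ls\lr p^{-8}$. Let $\pi_L$ be the law of independent geometric random variables $n_p\in\N_0$ with means $f_0(p)$. For every $L$, the density matrices $\Gamma_N(0)$ do not depend on $\nu$ and satisfy, in trace norm,
$$\lim_{N\to\infty}\mathfrak U_N\Gamma_N(0)\mathfrak U_N^*=\sum_n\pi_L(n)\,|\xi_n(1)\rangle\langle\xi_n(1)|.$$
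\end{itemize}
By A1, distinct modes have distinct lengths. The limit in A3 is the quasi-free state with quasi-particle distribution $f_0$. Restricting it to $\cN\le N$ and normalising gives admissible data.

Assumption A2 is generic in the following sense. One may take, for example, $\vh_0(r)=\e^{-r^2}/5$.

\begin{lem}\label{lem:generic}
Let $v_0$ satisfy \emph{A1} with strict inequalities for $r>0$. There are $\chi_j\in C_c^\infty(0,\infty)$ such that the potentials $\vh_0+\sum_jt_j\chi_j$, $t\in[-1,1]^\N$, satisfy \emph{A1} and lie in any prescribed Schwartz neighbourhood of $\vh_0$, and such that almost all of them satisfy \emph{A2}.
\end{lem}

\subsection{Times of order $N$ at fixed volume}
We shall see in Lemma~\ref{lem:kin} that $D>0$ whenever $\Delta=0$. Thus, for each triple of non-zero momenta, $\Delta$ vanishes for at most one $g$.

\begin{definition}
A \emph{resonance} is a triple $e=(k;p,q)$ of modes with $|p|\le|q|$ and $c_{kpq}\ne0$ such that $\Delta=0$ at some $g=g_e\in(1,2)$. We call $k$ the parent and $p,q$ the daughters, and we identify $e$ with the vector $\one_k-\one_p-\one_q\in\Z^{\mathcal P}$. For $\nu>0$, its time $\tau_e$ and its weight $w_e$ are defined by
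$$g_\nu(\tau_e)=g_e,\qquad w_e:=\frac{2\pi\,c_{kpq}^2\cV^2}{|\Lambda|\,D\,(g-1+\nu)}\bigg|_{g=g_e}.$$
If $p=q$, we divide $w_e$ by four.
\end{definition}

By A2, the numbers $g_e$ are distinct. The passage through a resonance is described by the following model.

\begin{lem}\label{lem:LZ}
Let $(\phi_j)$ be an orthonormal basis indexed by a finite interval of integers containing $0$. Let $J\phi_j=j\phi_j$, and let $X$ be an operator that raises $j$ by one. Denote by $S(Y)$ the propagator from $-Y$ to $Y$ of
\begin{equation}\label{LZ}
\i\partial_y\phi=(-yJ+X+X^*)\phi .
\end{equation}
Then $P(j):=\lim_{Y\to\infty}|\lr{\phi_j,S(Y)\phi_0}|^2$ exists. If $\theta:=\norm X\le1$, then, with absolute constants,
$$\big|P(1)-2\pi\norm{X\phi_0}^2\big|+\big|P(-1)-2\pi\norm{X^*\phi_0}^2\big|+\sum_{|j|\ge2}P(j)\ls\theta^{7/3},\qquad\sum_{|j|>10}P(j)\ls\theta^{10}.$$
\end{lem}

\begin{definition}
The \emph{collision chain} $n(\tau)$ is the Markov chain with initial law $\pi_L$ which, at time $\tau_e$, jumps from $n$ to $n+je$ with probability $P(j)$. Here Lemma~\ref{lem:LZ} is applied to $\phi_j=\xi_{n+je}$, for those $j$ with $n+je\ge0$, and to $X=(w_e/2\pi)^{1/2}b_k^*b_pb_q$.
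\end{definition}

A jump conserves $E_n(g_e)$, and $E_n(g)/g$ decreases in $g$. Hence the energy at most doubles. In particular, only finitely many resonances can affect a given initial configuration, and the chain is well defined.

Let $P_N^{\nu,\tau}(n)$ be the probability of finding the occupation numbers $n$ in the solution of \eqref{SE} at time $\rho\tau$, that is,
$$P_N^{\nu,\tau}(n):=\lr{\xi_n(g),\mathfrak U_N\Gamma_N(\rho\tau)\mathfrak U_N^*\,\xi_n(g)},\qquad g=g_\nu(\tau).$$

\begin{prop}\label{prop:chain}
Assume \emph{A1 -- A3}, and fix $L$ and $\tau\in[0,T]$. If $F(\nu,n)$ is bounded and continuous in $\nu$, then
$$\lim_{N\to\infty}\int_0^{\nu_T}\sum_nF(\nu,n)P_N^{\nu,\tau}(n)\d\nu=\int_0^{\nu_T}\E F(\nu,n(\tau))\d\nu .$$
\end{prop}

For $\nu=0$, the approximate solution \eqref{ansatz} below has a residual of order $N^{-3/2}$. The occupation numbers are then frozen on times of order $N$. This is why the drift is removed only after the other two limits.

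\subsection{The kinetic limit}
The limiting equation is globally well posed for our data.

\begin{lem}\label{lem:PDE}
Assume \emph{A1}, and let $f_0$ be as in \emph{A3}. For $\nu\in[0,\nu_T]$, equation \eqref{QB} with $g=g_\nu(\tau)$ and datum $f_0$ has a unique radial solution $f^\nu$ that is continuous on $[0,T]\times(\R^3\setminus\{0\})$ and satisfies $0\le f^\nu\ls\lr p^{-8}$. The map $\nu\mapsto f^\nu$ is continuous into $C([0,T],L^1(\R^3))$.
\end{lem}

For $\nu>0$, we can integrate the delta function in time. Given a triple of momenta, let $\tau_*$ be the time at which $\Delta=0$. Put $\kappa:=\cV^2/(4\pi^2D\,\dot g_\nu)$ at that time, and let $\cR^\tau(f):=\kappa\,\cR(f(\tau_*))$ if $\tau_*\in(0,\tau]$. Let $\cR^\tau(f):=0$ if there is no such time. Then \eqref{QB} reads
\begin{equation}\label{mild}
f(\tau,r)=f_0(r)+\frac12\int\cR^\tau(f)(r;x,r-x)\d x-\int\cR^\tau(f)(r+x;r,x)\d x .
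\end{equation}
Fix $\chi\in C_c(\R^3)$, even in each coordinate. We compare a configuration $n$ with a distribution $f$ through
$$\operatorname{dist}(n,f):=\min\bigg\{1,\ \bigg|\frac1{|\Lambda|}\sum_{p\in\mathcal P}\chi(p)n_p-\int_{\R^3}\chi(p)f(p)\frac{\d p}{(2\pi)^3}\bigg|\bigg\}.$$

\begin{prop}\label{prop:LLN}
Assume \emph{A1} and \emph{A2}, and fix $\nu\in(0,\nu_T)$. Let $f$ solve \eqref{mild} and be continuous on $[0,T]\times(\R^3\setminus\{0\})$. Suppose that $f$ is even in each coordinate and that $0\le f\ls\lr p^{-8}$. Start the collision chain from independent geometric variables with means $f_0=f(0)$. Then, for every $\tau\in[0,T]$,
$$\lim_{L\to\infty}\E\operatorname{dist}(n(\tau),f(\tau))=0.$$
\end{prop}

These results combine to give the main theorem.

\begin{thm}\label{thm:main}
Assume \emph{A1 -- A3}, let $T>0$ be arbitrary, and let $\tau\in[0,T]$. Then
$$\lim_{L\to\infty}\ \lim_{N\to\infty}\int_0^{\nu_T}\sum_nP_N^{\nu,\tau}(n)\operatorname{dist}\big(n,f^\nu(\tau)\big)\d\nu=0 .$$
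Moreover, the solution $f^0$ of the autonomous equation \eqref{QB} with $g\equiv1$ satisfies
$$\lim_{\nu_0\to0}\ \limsup_{L\to\infty}\ \limsup_{N\to\infty}\ \frac1{\nu_0}\int_0^{\nu_0}\sum_nP_N^{\nu,\tau}(n)\operatorname{dist}\big(n,f^0(\tau)\big)\d\nu=0 .$$
\end{thm}

The theorem is a law of large numbers: for most $\nu$, a single measurement of the occupation numbers reproduces the solution of \eqref{QB} with probability close to one. Isotropy of $f_0$ is used only in Lemma~\ref{lem:PDE}.

\section{Proofs}
\subsection{Preliminaries}
\begin{lem}\label{lem:kin}
Assume \emph{A1}. The following statements hold uniformly in $g\in[1,2]$.
\begin{itemize}
\item[(a)] The function $\Omega(r)/r$ is non-decreasing. Moreover, $\Omega(r)\asymp r\lr r$, $\Omega'(r)\asymp\lr r$, $|\Omega(r)-r^2|\ls1$ and $\sigma(r)\asymp\min\{r,1\}$.
\item[(b)] Let $0<p\le q$ and $k$ be numbers with $\Omega(k)=\Omega(p)+\Omega(q)$. Then $q<k\le p+q$ and $D>0$. For every $M$,
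$$\cV^2/D\ls_M\lr p^{-M},\qquad\cV^2\ls_M\lr p^{-M}\Pi .$$
\end{itemize}
\end{lem}
\begin{proof}
By A1, $r^2+2g\vh(r)$ is positive and non-decreasing. This gives (a), and also $\Omega(p+q)\ge\Omega(p)+\Omega(q)$, whence $k\le p+q$.

Put $\eta:=\partial_g\Omega/\Omega=(2g+\zeta)^{-1}$, where $\zeta(r):=r^2/\vh(r)$ is strictly increasing. Since $\Delta=0$,
$$D=\Omega(p)\big(\eta(p)-\eta(k)\big)+\Omega(q)\big(\eta(q)-\eta(k)\big).$$
As $\sigma^2=\zeta/(2g+\zeta)$, the first term equals $\vh(p)\sigma(p)\sigma(k)^2(1-\zeta(p)/\zeta(k))$. From $\Omega(k)\ge2\Omega(p)$ and (a) we get $k-p\gs k$. Also, $\zeta(p)/\zeta(k)\le p^2/k^2$ and $k\asymp q$. Hence the first term is $\asymp\vh(p)\Pi$.

The second term is positive. It is $\ls_M\lr q^{-M}\Pi$, because $k-q\le p$ and $|\eta'(r)|\ls_Mr\lr r^{-M}$ for every $M$. Thus $\vh(p)\Pi\ls D\ls_M\lr p^{-M}\Pi$. The lower bound yields $\cV^2\ls D^2/\Pi$, and (b) follows.
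\end{proof}

We shall also use bipolar coordinates,
\begin{equation}\label{bipolar}
\int_{\R^3}F(|x|,|r\pm x|)\d x=\frac{2\pi}{|r|}\iint_{|a-b|\le|r|\le a+b}F(a,b)\,ab\d a\d b .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
For each open interval with positive rational endpoints, choose a smooth $\chi_j\ge0$ that is positive exactly on it. If the $\chi_j$ are multiplied by sufficiently small constants, all the potentials lie in the given neighbourhood and satisfy A1.

Fix $L$ and linearly independent, finitely supported $m,m'\in\Z^{\mathcal P}$. For each of the $d$ modes in the union of their supports, select a $\chi_j$ that is non-zero at that mode and at no other. Freeze the remaining parameters. Then
$$(t,g)\mapsto\Big(\sum m_p\Omega(p),\ \sum m'_p\Omega(p)\Big)$$
is a submersion of $d+1$ variables into $\R^2$. Its zero set has dimension $d-1$, so the projection of this set to the $t$-variables is null. In the same way, $\sum m_p\Omega(p)\ne0$ at $g=1$ for almost every $t$. There are only countably many choices of $L,m,m'$.
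\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LZ}]
For $|y|\ge1$, replace $\phi$ by $\exp((X^*-X)/y)\phi$. Since $[J,X]=X$, the generator becomes
\begin{equation}\label{NF}
-yJ-[X,X^*]/y+O(\theta/y^2).
\end{equation}
The constant is absolute if $\theta\le1$. The first two terms are real and diagonal. Thus, on any interval contained in $\{|y|\ge Y\}$, $Y\ge1$, the propagator of \eqref{LZ} is a diagonal unitary up to $O(\theta/Y)$. This proves that the limit exists.

On $[-Y,Y]$, pass to the interaction picture with respect to $-yJ$ and expand to first order. The remainder is $O(\theta^2Y^2)$, and $|\int_{-Y}^Y\e^{\pm\i y^2/2}\d y|=\sqrt{2\pi}+O(1/Y)$. With $Y=\theta^{-1/3}$, all the errors in the vector of amplitudes are $O(\theta^{4/3})$. Squaring gives the first estimate.

For the second, let $Z:=\theta^{-|J|/2}$. Then $ZXZ^{-1}$ and $ZX^*Z^{-1}$ have norm at most one. The operator $Z$ commutes with the diagonal terms of \eqref{NF}. The remainder there is a convergent series of products of $X$ and $X^*$, so it is $O(y^{-2})$ after conjugation by $Z$. Gr\"onwall's inequality, applied on $|y|\ge1$ and on $[-1,1]$, gives $\norm{ZS(Y)Z^{-1}}\ls1$. Hence $\sum_j\theta^{-|j|}P(j)\ls1$.
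\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:PDE}]
By \eqref{bipolar} and Lemma~\ref{lem:kin}, the radial equation has the form
$$\partial_\tau f(r)=\int_{p\le q}\alpha(r,p)\,\cR(f)(r;p,q)\d p-\int_0^\infty\beta(r,q)\,\cR(f)(k;r,q)\d q .$$
In each integral, the remaining variable is determined by $\Delta=0$. The kernels are continuous, also in $g$, and satisfy
$$0\le\alpha\ls_Mp^2\lr p^{-M},\qquad0\le\beta\ls_Mq^2\lr r^{-1}\lr{\min\{r,q\}}^{-M}.$$
We have $q\ge r/2$ in the first integral. In the second, $k\ge\max\{r,q\}$ and $\d q\ls\lr r\d k$. In particular,
$$\int\beta\,\big(|f(q)|+|f(k)|\big)\d q\ls\norm f_{L^1}.$$
It follows that the right side of the equation is a bounded linear map plus a bounded quadratic map in the norm $\norm f_*:=\sup\lr r^8|f(r)|$. This gives a unique local solution. Every negative term contains the factor $f(r)$, so positivity is preserved. Keeping only the positive terms, we obtain
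\begin{equation}\label{supbound}
\norm{f(\tau)}_*\le\norm{f_0}_*+C\int_0^\tau(1+\norm f_{L^1})\norm f_*\d s .
\end{equation}

The collisions change $\int f\phi$ at a rate proportional to
$$\iiint_{p\le q}kpq\,\cV^2\delta(\Delta)\,\cR(f)\big(\phi(k)-\phi(p)-\phi(q)\big)\d k\d p\d q .$$
For $\phi=\Omega$ this vanishes. Hence $\mathcal E:=\int\Omega f$ satisfies $\dot{\mathcal E}=\dot g_\nu\int f\partial_g\Omega\ls\mathcal E$.

For $\phi=1$, the positive terms contain $f(k)$, $f(k)f(p)$ or $f(k)f(q)$. Integrate the delta function in $q$ for the first two and in $p$ for the third. Using $\cV^2\ls_M\lr p^{-M}\Pi$ and $r/\Omega'(r)\asymp\sigma(r)$, we bound them by constant multiples of $\mathcal E$, $\mathcal E\norm f_{L^1}$ and $\mathcal E^2$, respectively. Therefore $\norm f_{L^1}$, and by \eqref{supbound} also $\norm f_*$, stay bounded on $[0,T]$, uniformly in $\nu$.

On $\norm\cdot_*$-bounded sets, the kernel bounds show that the collision operator is Lipschitz in $L^1$, uniformly in $g$. For fixed $f$, it is $L^1$-continuous in $g$ by dominated convergence. Gr\"onwall's inequality now gives the continuity in $\nu$.
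\end{proof}

\subsection{Proof of Proposition~\ref{prop:chain}}
By A3, linearity and unitarity, we may start the evolution generated by $\HH$ from a single vector $\xi_{n^0}(1)$. We may also restrict $\nu$ to a compact subinterval of $(0,\nu_T)$. In this subsection, constants may depend on $L$, $n^0$ and this interval. With $g$ as the time variable, the equation is
\begin{equation}\label{slow}
\i\lambda^2c_\nu(g)\,\partial_g\psi=\HH(g)\psi,\qquad c_\nu(g):=|\Lambda|(g-1+\nu).
\end{equation}
By Duhamel's formula, a residual $\mathfrak r(g)$ in this equation causes an error $\ls\lambda^{-2}\int\norm{\mathfrak r}\d g$.

The chain stays in the finite set $\mathcal S:=\{n:E_n(1)\le2E_{n^0}(1)\}$. Let $\mathcal G$ be the finite set of values $g_e$ for which $n+e\ge0$ or $n-e\ge0$ for some $n\in\mathcal S$. For $Y\ge1$, we call $[g_e-Y\lambda,g_e+Y\lambda]$, $g_e\in\mathcal G$, a \emph{window}.

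\medskip\noindent\emph{Step 1: between the windows.}
Let $n\in\mathcal S$. The level $E_n$ meets other levels at only finitely many $g\in[1,2]$. Indeed, only finitely many levels come near it, and the analytic functions $g\mapsto\Omega(p)$ are linearly independent because their branch points $-|p|^2/(2\vh(p))$ are distinct.

Let $\mathsf R$ be the inverse of $\HH_2-E_n$ on $\{\xi_n\}^\perp$, extended by zero, and set
\begin{gather*}
\xi^{(1)}:=-\mathsf R\HH_3\xi_n,\qquad\omega:=\HH_3\xi^{(1)}+\HH_4\xi_n-\i c_\nu\partial_g\xi_n,\\
\mu:=\lr{\xi_n,\omega}\in\R,\qquad\xi^{(2)}:=-\mathsf R\omega .
\end{gather*}
These vectors contain a bounded number of quasi-particles, and $\xi^{(1)},\xi^{(2)}$ lie in the domain of $\HH_2$. Since $\lr{\xi_n,\HH_3\xi_n}=0$ by parity, \eqref{expansion} shows that
\begin{equation}\label{ansatz}
\exp\Big(-\i\int^g\frac{E_n+\lambda^2\mu}{\lambda^2c_\nu}\d g'\Big)\big(\xi_n+\lambda\xi^{(1)}+\lambda^2\xi^{(2)}\big)
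\end{equation}
solves \eqref{slow} through order $\lambda^2$.

Near $g_e\in\mathcal G$, put $d:=|g-g_e|$. By A2, the only levels meeting $E_n$ at $g_e$ are the $E_{n+je}=E_n+j\Delta$, and they cross transversally because $D>0$. Therefore
$$\norm{\xi^{(j)}}\ls d^{-j},\qquad\norm{\partial_g\xi^{(j)}}\ls d^{-j-1},\qquad|\mu|\ls d^{-1}.$$
The residual is $O(\lambda^3d^{-2}+\lambda^4d^{-3})$. On $d\ge Y\lambda$, it causes an error $O(1/Y)$. The two correction terms in \eqref{ansatz} are also $O(1/Y)$ there.

At a crossing outside $\mathcal G$, the operator $\HH_3$ does not connect $\xi_n$ to the crossing levels. Indeed, the only monomials of $\HH_3$ that can conserve the energy are those belonging to resonances. Hence $\xi^{(1)}$ and $\omega$ are smooth near such a crossing. In an $\epsilon$-neighbourhood of it we omit $\xi^{(2)}$, which causes an error $O(\epsilon)+O_\epsilon(\lambda)$. The remaining regions contribute $O_\epsilon(\lambda)$.

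Let $\lambda\to0$ and then $\epsilon\to0$. We conclude that, between the windows, $\xi_n$ evolves into $\xi_n$ times the phase in \eqref{ansatz}, up to an error $O(1/Y)+o(1)$.

\medskip\noindent\emph{Step 2: inside a window.}
Let $\mathsf P$ be the projection onto the span of the $\xi_{n+je}$. By A2, these levels are separated from the rest of the spectrum of $\HH_2$ near $g_e$. Let the coefficient vector $(\gamma_j)$ solve the finite system obtained from \eqref{slow} by replacing $\HH$ with the matrix of $\mathsf P(\HH_2+\lambda\HH_3)\mathsf P$. Then
$$\sum_j\gamma_j\Big(\xi_{n+je}-\lambda(\HH_2-E_{n+je})^{-1}(1-\mathsf P)\HH_3\xi_{n+je}\Big)$$
has residual $O(\lambda^2)$. Across the window, the resulting error is $O(Y\lambda)$.

Remove the phase $\exp(-\i\int E_n/(\lambda^2c_\nu))$ and set $y:=(D/c_\nu)^{1/2}(g-g_e)/\lambda$, with $D$ and $c_\nu$ evaluated at $g_e$. By \eqref{vertex}, the coefficients of the finite system converge, uniformly on the window, to those of \eqref{LZ} with $X=(w_e/2\pi)^{1/2}b_k^*b_pb_q$.

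\medskip\noindent\emph{Step 3: interference.}
Fix $\nu$ with $g_\nu(\tau)\notin\mathcal G$. A \emph{history} $h$ is a function from $[1,g_\nu(\tau)]$ to the configurations that starts at $n^0$, changes by an integer multiple of $e$ at each $g_e\in\mathcal G$, and is otherwise constant. There are finitely many histories.

Steps 1 and 2 express the state at time $\rho\tau$ as a sum over histories, up to $O(1/Y)+o(1)$. The amplitudes satisfy $|A_h|\le1$. As $N\to\infty$ and then $Y\to\infty$, the number $|A_h|^2$ tends to the probability of $h$ for the collision chain.

Now replace $\nu$ by $\nu+s/\rho$, with $0\le s\le S$. All the estimates are uniform in $s$, and
$$\frac1{\lambda^2c_{\nu+s/\rho}}-\frac1{\lambda^2c_\nu}=-\frac s{(g-1+\nu)^2}+O_S(\rho^{-1}).$$
The phases involving $\mu$ change by $O_S(\rho^{-1}\log N)$, and the limiting matrices of Step 2 do not change. The shift of the endpoint $g_\nu(\tau)$ produces a phase that depends only on the final configuration. Apart from this phase, $A_h$ is therefore replaced by
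$$A_h\,\e^{\i s\Phi_h(\nu)}+o(1),\qquad\Phi_h(\nu):=\int_1^{g_\nu(\tau)}\frac{E_{h(g)}(g)}{(g-1+\nu)^2}\d g .$$

Let $h\ne h'$ end in the same configuration. The function $W(g):=E_{h(g)}(g)-E_{h'(g)}(g)$ is continuous, and it vanishes before the first and after the last resonance of these histories. It does not depend on $\nu$ as long as the set of resonances passed is unchanged. Immediately after the histories first separate, $W=j\Delta$ with $j\ne0$. Thus $W\not\equiv0$.

The analytic function $\nu\mapsto\int W(g)(g-1+\nu)^{-2}\d g$ on $(0,\infty)$ is then not identically zero. Otherwise its expansion at $\nu=\infty$ would show that all moments of $W$ vanish. Consequently, $\Phi_h(\nu)\ne\Phi_{h'}(\nu)$ for all such pairs, except for countably many $\nu$.

For the remaining $\nu$, averaging over $s$ makes every cross term $O_\nu(1/S)$. Letting $Y\to\infty$, we obtain
$$\limsup_{N\to\infty}\sum_n\bigg|\frac1S\int_0^SP_N^{\nu+s/\rho,\tau}(n)\d s-\PP(n(\tau)=n)\bigg|=O_\nu(1/S).$$
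Multiply by $F$, integrate over $\nu$, and let $S\to\infty$ by dominated convergence. The shift of $\nu$ by $s/\rho$ does not affect the limit of the integral, since $F$ is bounded and continuous in $\nu$ and the limiting law is supported in $\mathcal S$. This proves the proposition.\qed

\subsection{Proof of Proposition~\ref{prop:LLN}}
From now on, constants may depend on $\nu$ and $f$, but not on $L$. Only resonances with $\tau_e\le T$ are considered. For sequences indexed by $\mathcal P$, put
$$\norm x_1:=L^{-3}\sum_r|x_r|,\qquad\size x:=L^{-3}\sum_r\lr r^4(|x_r|+x_r^2).$$
A star denotes the supremum of the absolute value over time. For $r\in e=(k;p,q)$, let $r',r''$ be the other two entries of $e$. Define
$$\iota_e(x):=x_px_q+x_k(1+x_p+x_q),\qquad l_e^r(x):=x_{r'}+x_{r''}+\one(r=k),\qquad a_e^r(x):=l_e^r(x)+x_{r'}x_{r''}.$$
We write $\cR_e(x)$ for $\cR$ evaluated on the triple $e$, and $e_r$ for the components of the vector $e$.

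Two facts are used repeatedly. First, two entries of a resonance determine the third up to at most eight choices. Second, by Lemma~\ref{lem:kin},
\begin{equation}\label{weight}
w_e\ls_ML^{-3}\lr p^{-M}.
\end{equation}

\begin{lem}\label{lem:sums}
Let $K\ge1$. The following statements hold uniformly over $x\ge0$ with $\size x\le K$.
\begin{itemize}
\item[(a)] $\sup_r\sum_{e\ni r}w_ea_e^r(x)\ls K$ and $L^{-3}\sum_e\lr k^4w_e\iota_e(x)\ls K^2$.
\item[(b)] If the sums in \emph{(a)} are restricted to $|k|>R$, both quantities tend to zero as $L\to\infty$ and then $R\to\infty$.
\item[(c)] Let $I$ range over the intervals of length at most $h$, and fix $R$. As $L\to\infty$ and then $h\to0$,
$$\sup_{r,I}\sum_{e\ni r,\ \tau_e\in I,\ |k|\le R}w_e\to0,\qquad\sup_{r,I}\sum_{e\ni r,\ \tau_e\in I}w_el_e^r(x)\to0 .$$
\end{itemize}
\end{lem}
\begin{proof}
Let $W_r$ be the total weight of the resonances with $r\in\{k,q\}$. After suitable reflections of the coordinates, $k=p+q$, and Lemma~\ref{lem:kin}(a) gives $|p\cdot q|\ls1$. Thus $p$ lies within distance $C\lr p^2/|r|$ of the plane $r^\perp$. Summing \eqref{weight}, we find
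$$W_r\ls\min\{1,\ |r|^{-1}+L^{-1}\}.$$
Together with the two facts above and the Cauchy--Schwarz inequality, this gives the first bound in (a).

If $|k|>R$, then $|q|>R/2$. The terms containing $x_k$ or $x_q$ then contribute $O(KR^{-2})$. All other terms have $r\in\{k,q\}$ and contribute $O(W_r+\sqrt{KW_r})$. This proves the first assertion of (b). The second assertions of (a) and (b) follow from $\iota_e\le x_ka_e^k+x_qa_e^q$ and $\lr k\ls\lr q$.

For (c), parametrise the other two modes by $y$ and $r+y$, up to reflections, where $y\in L^{-1}\prod_i\ell_i^{-1}\Z$ and $|y|\le R$. Fix $g_0\in g_\nu(I\cap[0,T])$. The function $\vh\sigma$ is Lipschitz and vanishes at zero, so $|\partial_g\Delta|\ls|r|$. Hence $\tau_e\in I$ implies $|\Delta|\ls h|r|$ at $g_0$.

The points with $|y|\le2\epsilon$ contribute $O((\epsilon+1/L)^3)$. On the lattice cell of any other relevant point, $|\nabla_y\Delta|\ls_R|r|/\epsilon$ for large $L$. If $r$ is a daughter, this follows from $|\nabla\Omega(r+y)-\nabla\Omega(y)|\ls_R|r|/|y|$. If $r$ is the parent, it follows from $|r|>2\epsilon$. These cells therefore lie in the set
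$$\big\{|y|\le R+1:\ |\Delta|\le C_R\,(h+(\epsilon L)^{-1})\,|r|\big\}.$$
By \eqref{bipolar} and $\Omega'\gs1$, this set has volume $O_R(h+(\epsilon L)^{-1})$. This proves the first limit. The second follows from the first, from (b) and from the Cauchy--Schwarz inequality.
\end{proof}

\noindent\emph{Step 1: stopping.}
Fix a large $K$ and put $H:=\lfloor L^{1/100}\rfloor$. Replace $n_r(0)$ by $\min\{n_r(0),H\}$. This preserves independence and, with probability tending to one, changes nothing.

We freeze the chain as soon as the running maxima satisfy $\size{n^*}>K$ or $\max_rn_r^*>H$. We also freeze it when a jump with $|j|>10$ is proposed, and we do not perform that jump. A resonance is \emph{active} if the chain has not been frozen before it.

As long as $\size{n^*}\le K$, all occupied modes have $|r|\le(KL^3)^{1/4}$. For large $L$, we may therefore discard the resonances with $|k|>L$, and finitely many remain. In sums over $e$, time-dependent quantities are evaluated just before $\tau_e$.

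At an active resonance, Lemma~\ref{lem:LZ} applies with $\theta^2\ls w_eH^3$. No jump is possible unless $\iota_e(n)\ge1$. The probability of proposing $|j|>10$ is thus $\ls L^{-11}w_e\iota_e(n)$. By Lemma~\ref{lem:sums}(a), with probability tending to one, no such jump is ever proposed.

Write $\PP_e$ and $\E_e$ for conditioning on the past. For $p\ne q$ we have
$$2\pi\norm{X\phi_0}^2=w_en_pn_q(n_k+1),\qquad2\pi\norm{X^*\phi_0}^2=w_en_k(n_p+1)(n_q+1).$$
For $p=q$, the same expressions are upper bounds up to a factor of two. Hence, at an active resonance,
\begin{align}
\E_ej&=w_e\cR_e(n)+O\big(L^{-1/4}w_e\iota_e(n)\big)&&\text{if }p\ne q,\label{drift}\\
\PP_e(j\ne0)&\ls w_e\big(n_ra_e^r(n)+\min\{a_e^r(n),\iota_e(n)\}\big)&&\text{for each }r\in e.\label{jump}
\end{align}
To check \eqref{jump}, distinguish the cases $n_r=0$ and $n_r\ge1$.

\medskip\noindent\emph{Step 2: moments.}
Let $A_r$ and $I_r$ be the sums of $w_ea_e^r(n)$ and of $w_e\min\{a_e^r(n),\iota_e(n)\}$, respectively, over the active $e\ni r$. By Lemma~\ref{lem:sums}(a),
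\begin{equation}\label{AI}
I_r\le A_r\ls K,\qquad L^{-3}\sum_r\lr r^4I_r\ls K^2 .
\end{equation}
Fix $b\in\N$. The jumps are bounded, so \eqref{jump} shows that the running value of $\e^{-CA_r}(n_r^*)^b-CI_r$ is a supermartingale for some $C=C(b)$. Therefore
\begin{equation}\label{moment}
\E\big[\e^{-CA_r}(n_r^*)^b\big]\ls_bf_0(r)+\E I_r ,
\end{equation}
with constants independent of $K$. In particular,
\begin{equation}\label{momentK}
\sup_r\E(n_r^*)^b+L^{-3}\sum_r\lr r^4\E(n_r^*)^b\le C_{K,b}.
\end{equation}
Taking $b=400$ shows that $\PP(\max_rn_r^*>H)\to0$.

\medskip\noindent\emph{Step 3: fluctuations of single modes.}
Each $n_r$ fluctuates by an amount of order one. We isolate this fluctuation as follows. Let $m_r(0):=n_r(0)-\E n_r(0)$, and at each $e\ni r$ update
$$m_r\ \mapsto\ (1+\gamma_e^r)\,m_r+e_r(j-\E_ej),\qquad\gamma_e^r:=\one(p\ne q)\,e_rw_e\,\partial_{x_r}\cR_e(f).$$
The numbers $\gamma_e^r$ are deterministic, are $O(L^{-3})$, and satisfy $\sum_e|\gamma_e^r|\ls1$. Thus $m_r$ is a martingale multiplied by a deterministic factor $\asymp1$.

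Let $V_r$ be the sum of $|m_r(0)|$ and the total variation of $m_r$. By Doob's inequality and \eqref{jump},
$$\E(m_r^*)^2+\E V_r\ls f_0(r)+\E(n_r^*A_r+I_r).$$
Consequently,
\begin{equation}\label{mbound}
\sup_r\E\big[(m_r^*)^2+V_r\big]+\E\size{m^*}\le C_K .
\end{equation}
Moreover, $m_r^*\le C_KH$ surely, because $n_r$ and the sum of the $|\E_ej|$ over $e\ni r$ obey this bound.

For two or four distinct modes $r_i$ and deterministic times $t_i$, we claim that
\begin{equation}\label{decor}
\Big|\E\prod_im_{r_i}(t_i)\Big|\le C_KL^{-2}.
\end{equation}
To see this, consider the product of the underlying martingales, each stopped at its time $t_i$. Initially it has mean zero. Its mean can change only at a resonance containing at least two of the $r_i$. There are boundedly many of these, and each contributes at most $C_KH^2\,\E j^2\le C_KH^5L^{-3}$.

Let $\sum'$ denote summation over resonances with $p\ne q$. Fix $R$ and uniformly bounded deterministic coefficients $c_e$. Let each $Z_e$ be one of $m_{r'}$, $m_{r''}$ and $m_{r'}m_{r''}$. Then, uniformly in $r$,
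\begin{equation}\label{average}
\lim_{L\to\infty}\E\sup_\tau\bigg|\sideset{}{'}\sum_{e\ni r,\ |k|\le R,\ \tau_e\le\tau}c_ew_eZ_e\bigg|=0 .
\end{equation}
For fixed $\tau$, expand the second moment. Two resonances that share only $r$ are covered by \eqref{decor}. Each resonance shares a further mode with boundedly many others, and these pairs contribute $O_{K,R}(H^4L^{-3})$ in total. To insert the supremum, use a finite grid of times, together with Lemma~\ref{lem:sums}(c) and $\E|Z_e|\le C_K$.

\medskip\noindent\emph{Step 4: consistency.}
Set
$$d_r(\tau):=f_0(r)+\sideset{}{'}\sum_{e\ni r,\ \tau_e\le\tau}e_rw_e\cR_e(f)-f(\tau,r).$$
We show that $\norm{d^*}_1\to0$. By \eqref{weight} and the decay of $f$, we have $d_r^*\ls\lr r^{-8}$. It therefore suffices to prove that $d^*_{r_L}\to0$ whenever the modes $r_L$ converge to a point with positive components.

For such a mode $r$, consider $x\in L^{-1}\prod_i\ell_i^{-1}\Z$ and take absolute values componentwise. The triples $(r;x,r-x)$ list each resonance with parent $r$ and $p\ne q$ twice. The triples $(r+x;r,x)$ list each resonance with daughter $r$ once.

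Except for $x$ in finitely many planes, $c_{kpq}^2=1/8$, and then $w_e=L^{-3}\kappa$. The sum in $d_r$ is thus a Riemann sum for the integrals in \eqref{mild}. The integrands are $O_r(\lr x^{-8})$. They are continuous except where a momentum vanishes or $\tau_*\in\{0,\tau\}$, and this is a null set by \eqref{bipolar}. Hence the sums converge for each $\tau$. The convergence is uniform, since the gain and loss parts are monotone in $\tau$ and have continuous limits.

\medskip\noindent\emph{Step 5: stability.}
Until the chain is frozen, define $z:=n-m-f$. Then
\begin{equation}\label{z}
z_r(\tau)=\sideset{}{'}\sum_{e\ni r,\ \tau_e\le\tau}e_rw_e\big(\cR_e(n)-\cR_e(f+m)\big)+B_r(\tau).
\end{equation}
Here $B_r$ is the sum of $z_r(0)$, of $d_r$, of the errors in \eqref{drift}, of the mean jumps at resonances with $p=q$, and of
\begin{equation}\label{source}
\sideset{}{'}\sum_{e\ni r,\ \tau_e\le\tau}e_rw_e\big(\cR_e(f+m)-\cR_e(f)-m_r\,\partial_{x_r}\cR_e(f)\big).
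\end{equation}
We claim that $\norm{B^*}_1\to0$ in probability. The first two contributions tend to zero by the geometric tails and by Step 4. The third is $O_K(L^{-1/4})$. The fourth is $O_K(H^2L^{-3})$, because each mode belongs to boundedly many resonances with $p=q$.

To treat \eqref{source}, we may by \eqref{mbound} work on the event $\size{m^*}\le K'$, and let $K'\to\infty$ at the end. By Lemma~\ref{lem:sums}(b), we may then restrict the sum to $|k|\le R$.

The polynomial $\cR_e$ has degree two and is affine in each variable. So each term of \eqref{source} is either covered by \eqref{average} or has the form $m_rm_{r'}$. In the latter case, summation by parts bounds the sum by $2V_r$ times a supremum as in \eqref{average}. It therefore tends to zero in probability, uniformly in $r$. It is also bounded by $CK'm_r^*$, which is uniformly integrable by \eqref{mbound}. This proves the claim.

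Let $x:=n^*+m^*+f^*$, with $n^*$ taken just before the last active resonance. Then $\size x\ls K+K'$ and
$$|\cR_e(n)-\cR_e(f+m)|\le\sum_{r\in e}|z_r|\,l_e^r(x).$$
By Lemma~\ref{lem:sums}(c), there is an $h>0$, independent of $L$, with the following property for large $L$. On any interval of length $h$, the sum in \eqref{z} increases the running value of $\norm{z^*}_1$ by at most half of its value at the end of the interval. Iterating over $\lceil T/h\rceil$ intervals gives $\norm{z^*}_1\le C_{K,K'}\norm{B^*}_1$. Thus
\begin{equation}\label{zsmall}
\norm{z^*}_1\to0\quad\text{in probability.}
\end{equation}

\medskip\noindent\emph{Step 6: removal of the stopping.}
By Lemma~\ref{lem:sums}(b), we can choose $R=R(K)$ so that, for large $L$, the active resonances with $|k|>R$ contribute at most one to each $A_r$, and at most one to
$$\mathcal I:=L^{-3}\sum_{e\text{ active}}\lr k^4w_e\iota_e(n).$$
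In particular, $A_r\le1$ for $|r|>R$. The resonances with $|k|\le R$ and $p=q$ contribute $o(1)$ to these quantities.

In the remaining terms, insert $n=f+m+z$. The terms containing $z$ are controlled by \eqref{zsmall}. The other terms containing $m$ are controlled by \eqref{average}. In the case of $\mathcal I$, we group each monomial by a mode of $e$ that does not occur in it. The terms containing only $f$ are bounded by Lemma~\ref{lem:sums}(a) with $x=f^*$. Hence there is a constant $M_0$, \emph{independent of $K$}, such that
$$\PP(\mathcal I>M_0)\to0,\qquad L^{-3}\sum_{|r|\le R}\PP(A_r>M_0)\to0 .$$
Since $\mathcal I\ls K^2$ surely, it follows that
$$\limsup_{L\to\infty}L^{-3}\sum_r\lr r^4\E I_r\le3M_0.$$

Now split $\E(n_r^*)^2$ according to whether $A_r\le M_0$. If so, use \eqref{moment}. If not, use the Cauchy--Schwarz inequality and \eqref{momentK} with $b=4$. This yields
$$\limsup_{L\to\infty}\E\size{n^*}\le C,$$
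with $C$ independent of $K$. Together with Steps 1 and 2, we see that the stopped chain differs from the original one with probability at most $C/K+o(1)$.

On the complementary event, $n=f+m+z$ throughout $[0,T]$. In $|\Lambda|^{-1}\sum\chi(p)n_p$, the contribution of $z$ tends to zero in probability by \eqref{zsmall}. The contribution of $m$ tends to zero in $L^2$ by \eqref{mbound} and \eqref{decor}. The contribution of $f$ is a Riemann sum converging to $(2\pi)^{-3}\int\chi f$. Letting $K\to\infty$ completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:PDE}, the function $F(\nu,n):=\operatorname{dist}(n,f^\nu(\tau))$ is bounded and continuous in $\nu$. Proposition~\ref{prop:chain} identifies the limit $N\to\infty$ in the first assertion as
$$\int_0^{\nu_T}\E\operatorname{dist}\big(n(\tau),f^\nu(\tau)\big)\d\nu.$$
As $L\to\infty$, this tends to zero by Proposition~\ref{prop:LLN} and dominated convergence. The second assertion follows from the first, from the inequality
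$$\operatorname{dist}(n,f^0(\tau))\le\operatorname{dist}(n,f^\nu(\tau))+\norm\chi_{L^\infty}\norm{f^\nu(\tau)-f^0(\tau)}_{L^1},$$
and from the continuity of $\nu\mapsto f^\nu$ at $\nu=0$.\qed

\end{document}
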